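# Zariski dense orbits via cohomological Lyapunov multipliers, and a proof of Zhang's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove S.-W. Zhang's conjecture that every polarized endomorphism of a projective variety over $\overline{\mathbb Q}$ has an algebraic point with Zariski dense orbit. More generally, over any algebraically closed field of characteristic zero, we prove the Zariski dense orbit conjecture for every dominant rational map whose cohomological Lyapunov multipliers satisfy a non-resonance condition. This covers all maps of large topological degree, all rational self-maps of surfaces, and all rational self-maps of threefolds except those with $\lambda_1=\lambda_2=\lambda_3$.

## 1. Introduction

Let $\mathbf k$ be an algebraically closed field of characteristic zero, $X$ an irreducible variety of dimension $d\ge1$ over $\mathbf k$, and $f:X\dashrightarrow X$ a dominant rational map.

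**Zariski dense orbit conjecture (ZDO)** ([MS], [ABR]). *If every $f$-invariant rational function is constant, then some $x\in X(\mathbf k)$ has a well-defined, Zariski dense forward orbit.*

This extends the following conjecture.

**Zhang's conjecture** ([Zh, Conjecture 4.1.6]). *A dense orbit exists if $f$ is a polarized endomorphism, that is, if $X$ is projective and $f$ is a morphism with $f^*L\simeq L^{\otimes q}$ for some ample $L$ and $q\ge2$.*

### 1.1. Previous results

Amerik and Campana [AC] proved ZDO for uncountable $\mathbf k$. Over countable fields such as $\overline{\mathbb Q}$, the main known cases are these.

* **Maps with special structure:** split polynomial maps [MS], endomorphisms of $(\mathbb P^1)^n$ (Xie–Tucker, in [X3]), and endomorphisms of abelian and semiabelian varieties [GSc], [GSa].
* **Maps satisfying a genericity condition:** generic endomorphisms of $\mathbb P^n$ [Fa], and maps over $\overline{\mathbb Q}$ having a fixed point with multiplicatively independent eigenvalues [ABR].
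* **Surfaces:** birational maps [X1], polynomial endomorphisms of $\mathbb A^2$ [X2], and endomorphisms of projective surfaces [X3], [JXZ].
* **Higher dimension:** birational maps over $\overline{\mathbb Q}$ whose dynamical degrees satisfy $\lambda_3<\lambda_1$, by Matsuzawa and Xie [MX], extending [MW].

To my knowledge, Zhang's conjecture was open already for endomorphisms of $\mathbb P^3$, and ZDO was open already for rational self-maps of $\mathbb P^2$.

### 1.2. New results

The dynamical degrees are
$$\lambda_i=\lim_{n\to\infty}\big((f^{n*}L)^i\cdot L^{d-i}\big)^{1/n},$$
where $L$ is ample on a projective model and the intersection is computed on the graph of $f^n$. They are birational invariants, they are log-concave in $i$, and $\lambda_0=1$, $\lambda_d=\deg f$ ([DS], [Tr]). The *cohomological Lyapunov multipliers* [X4] are $\mu_i=\lambda_i/\lambda_{i-1}$. Thus
$$\mu_1\ge\dots\ge\mu_d>0,\qquad \mu_1\cdots\mu_d=\deg f .$$

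**Definition.** A *resonance* of $f$ is a nonempty set $I\subset\{2,\dots,d\}$ such that $\prod_{i\in I}\mu_i=1$, and such that $d\notin I$ if $\mu_d<1$.

**Theorem A.** *Suppose $f$ has infinite order, and let $U\subset X$ be a nonempty open set. There is $x\in U(\mathbf k)$, with well-defined orbit contained in $U$, whose orbit closure either equals $X$ or has codimension $|I|$ for some resonance $I$. If every $f$-invariant rational function is constant, $x$ can be chosen so that the codimension is not $1$.*

*In particular, ZDO holds for every $f$ with no resonance of cardinality at least $2$.*

**Corollary B.** *If $\lambda_d>\lambda_{d-1}$, then $f$ has a Zariski dense orbit in $X(\mathbf k)$. In particular, Zhang's conjecture holds in every dimension. Its conclusion also holds for int-amplified endomorphisms, those with $f^*L-L$ ample for some ample $L$.*

**Corollary C.** *ZDO holds for every dominant rational map in each of the following cases:*

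1. *$d\le2$;*
2. *$d=3$, unless $\lambda_1=\lambda_2=\lambda_3$;*
3. *$d=4$, unless $\lambda_1=\lambda_3$ or $\lambda_2=\lambda_3=\lambda_4$;*
4. *$d\ge3$, and either $\lambda_3<\lambda_1$ or $\lambda_{d-2}<\lambda_d$.*

**Corollary D.** *Rational points are potentially dense on the following varieties over number fields:*

1. *every geometrically irreducible variety with a dominant rational self-map satisfying $\lambda_d>\lambda_{d-1}$;*
2. *the variety of lines of every cubic fourfold in a certain nonempty Zariski open subset of the space of cubics.*

For int-amplified endomorphisms, (1) was known in dimension at most three and for non-uniruled varieties [JSZ]. Amerik and Voisin [AV] proved the conclusion of (2) under an arithmetic genericity condition, rather than on a Zariski open set.

We do not prove ZDO in full. For example, maps with $\lambda_1=1$ in dimension at least three are not covered.

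### 1.3. Method and credit

Song, Xie and Yang [SXY] prove that the growth rate of heights along a dense orbit of an endomorphism is one of the $\mu_i$. Matsuzawa [Ma] proves this for generic orbits of rational maps. The idea is that the multipliers determine big divisors ([X4], [X5]), and a big divisor constrains everything outside its base locus.

We apply this idea to the closure $V$ of an orbit that is not yet known to be dense.

1. Outside a fixed closed set, the multipliers of a periodic subvariety, measured at a fixed large iterate, are close to multipliers of $f$, **counted with multiplicity** (Section 3).
2. Hilbert irreducibility gives a starting point for which an iterate of $f$ has **the same topological degree on $V$ as on $X$** (Section 4). The multipliers that $V$ omits therefore have product $1$.
3. Height growth along the forward and backward orbit forces $V$ to retain $\mu_1$, and also $\mu_d$ if $\mu_d<1$ (Section 5).

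Step 1 extends Xie's recursive inequality [X4, Theorem 3.7] so that it detects multiplicities. Step 2 uses the invariant $p$-adic polydiscs of Bell–Ghioca–Tucker [BGT] and Amerik [Am2], and is a nonlinear analogue of the Kummer argument behind Néron's specialization theorem. Hilbert irreducibility is used for a different purpose in [X3] and [MX]. I recall that H. Pasten has also used it in work on dense orbits, although I have not been able to consult that work. The forward half of Step 3 follows [MX]. The exclusion of hypersurfaces is Cantat's argument [Ca], which we reprove in the form needed.

## 2. Conventions and quoted results

Since $U$ is arbitrary, Theorem A is birationally invariant. We may therefore assume that $X$ is smooth and projective and that $f:U\to X$ is an étale morphism. Fix a very ample line bundle $L$ and a finite morphism $\pi:X\to\mathbb P^d$ with $\pi^*\mathcal O(1)=L$.

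These data are defined over a finitely generated field $K_0$. Dynamical degrees and dimensions of orbit closures are unchanged by field extension, and invariant functions remain invariant. So **we assume $\mathbf k=\overline{K_0}$.** Subvarieties are closed and irreducible.

We use the following standard results.

**(F1) Siu's inequality** [Laz, Theorem 2.2.15]. Let $A,B$ be nef $\mathbb Q$-divisors on a projective variety of dimension $r\ge1$, and let $\tau\in\mathbb Q_{>0}$. If $\tau B^r>r\,A\cdot B^{r-1}$, then $\tau B-A$ is big.

**(F2) Hodge index** (see [Laz, §1.6]). On a projective variety of dimension $r$, a product of $r$ nef and big divisors is positive. If $\Omega$ is a product of $r-2$ nef divisors, the form $\langle A,B\rangle=A\cdot B\cdot\Omega$ has at most one positive eigenvalue. Hence, for nef $A,B,H$ with $\langle H,H\rangle>0$,
$$\langle A,B\rangle^2\ge\langle A,A\rangle\langle B,B\rangle,\qquad \langle A,B\rangle\langle H,H\rangle\le2\langle A,H\rangle\langle B,H\rangle .$$
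For the second inequality, write $A=aH+A'$ and $B=bH+B'$ with $A',B'\perp H$. Then $-\langle A',A'\rangle\le a^2\langle H,H\rangle$, and similarly for $B'$. Now apply Cauchy–Schwarz on the negative semidefinite space $H^\perp$.

**(F3) Heights** ([Mo]; see [SXY, §2.2]). Divisors $D$ on projective varieties over $\mathbf k$ have Moriwaki heights $h_D$, which are Weil heights when $K_0$ is a number field. They are additive and functorial up to $O(1)$, and bounded below off the base locus. Ample heights have the Northcott property for points of bounded degree. Consequently:

* if $D$ is big, then $h_D$ is bounded below on a nonempty open set;
* on an irreducible projective curve with $\deg B>0$, we have $h_A/h_B\to\deg A/\deg B$ as $h_B\to\infty$.

We fix $h=h_L\ge1$ on $X(\mathbf k)$.

**(F4) Hilbert irreducibility.** Let $K$ be finitely generated over $\mathbb Q$, let $p$ be a prime, and let $C\to\mathbb P^1_K$ be a finite morphism of degree $\Delta$ from an integral curve. The set of $t\in\mathbb Q$ whose fibre is a single closed point of degree $\Delta$ is dense in $\mathbb Q_p$.

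Indeed, $K$ is finite over a purely transcendental field $\mathbb Q(\mathbf u)$. A primitive element of $K(C)/\mathbb Q(\mathbf u,t)$ gives an irreducible polynomial in $\mathbb Q[t,\mathbf u,Y]$. Hilbert's theorem over $\mathbb Q$ [La, Chapter 9, §§2–3] says that it stays irreducible for a $p$-adically dense set of values of $t$.

**(F5) Counting preimages.** If $V'\to V$ is a dominant quasi-finite morphism of irreducible varieties, the number of preimages of a normal point of $V$ is at most the degree. This follows from the finite case by Zariski's main theorem.

**(F6) Embedding** [Cs]. A finitely generated domain of characteristic zero embeds in $\mathbb Z_p$ for infinitely many $p$.

**(F7) Twisted Lang–Weil** (Hrushovski; see [Va]). Let $\varphi$ be a dominant rational self-map of a geometrically irreducible variety over $\mathbb F_p$. There are $n\ge1$ and an $\overline{\mathbb F}_p$-point $u$ in the domain of $\varphi$ with $\varphi(u)=\mathrm{Frob}^n(u)$.

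**(F8) Interpolation** [Po]. Let $E/\mathbb Q_p$ be finite, with $p\ge3$. If $g\in\mathcal O_E\langle w_1,\dots,w_d\rangle^d$ satisfies $g(w)\equiv w\pmod p$, there is $G\in\mathcal O_E\langle w,t\rangle^d$ with $G(w,n)=g^n(w)$ for all integers $n\ge0$.

## 3. Multipliers of periodic subvarieties

We first show that Siu's inequality on a complete intersection restricts to all subvarieties outside a single closed set.

**Lemma 3.1.** *Let $Y$ be a projective variety of dimension $d$, $A$ a big and base point free line bundle, and $B$ a nef $\mathbb Q$-divisor. Let $0\le e<d$ and $\tau\in\mathbb Q_{>0}$ satisfy*
$$\tau\,A^e\cdot B^{d-e}>(d-e)\,A^{e+1}\cdot B^{d-e-1}.$$
*There is a proper closed set $Z\subset Y$ with the following property. For every subvariety $T\not\subset Z$ of dimension $r>e$ and every product $\Omega$ of $r-e-1$ nef divisors,*
$$A^{e+1}\cdot\Omega\cdot T\le\tau\,A^e\cdot B\cdot\Omega\cdot T .$$

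*Proof.* Put $P=|A|^e$, a point if $e=0$, and
$$\mathcal Y=\{(y,H_1,\dots,H_e)\in Y\times P:\ y\in H_1\cap\dots\cap H_e\}.$$
Since $A$ is base point free, $\mathcal Y\to Y$ is a locally trivial bundle whose fibre is a product of projective spaces, of total dimension $\dim P-e$.

By Bertini's theorem, the generic fibre of $\mathcal Y\to P$ is geometrically integral of dimension $d-e$. By (F1), $\tau B-A$ is big on it, so a positive multiple has a nonzero section $\sigma$ there. Spread $\sigma$ out over a dense open subset of $P$. Let $\mathcal Y^\circ\subset\mathcal Y$ be the nonempty open set where $\sigma$ is defined and nonzero. Its image in $Y$ is open; let $Z$ be the complement.

Let $T\not\subset Z$. Its preimage $\mathcal T\subset\mathcal Y$ is irreducible of dimension $\dim P+r-e$ and meets $\mathcal Y^\circ$. So the general fibre of $\mathcal T\setminus\mathcal Y^\circ\to P$ has dimension less than $r-e$.

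For general $(H_1,\dots,H_e)$, the class $A^e\cdot T$ is represented by an effective $(r-e)$-cycle supported on $T\cap H_1\cap\dots\cap H_e$. By the dimension bound, $\sigma$ vanishes identically on no component of this cycle. Hence $(\tau B-A)\cdot\Omega\cdot A^e\cdot T\ge0$. ∎

Write $\varphi=f^m$. Let $V\subset X$ be a subvariety of dimension $r\ge1$ meeting the locus where $\varphi$ is defined and étale. Write $\varphi(V)$ for the closure of its image, and $\Gamma_V\subset X\times X$ for the closure of the graph of $\varphi|_V$. Let $A_0,A_1$ be the pullbacks of $L$ from the source and the target. Set
$$\deg_i(V)=A_1^i\cdot A_0^{r-i}\cdot\Gamma_V,\qquad \nu_i(V)=\frac{\deg_i(V)}{\deg_{i-1}(V)}\quad(1\le i\le r).$$
These numbers depend on $m$. By (F2), $\nu_1(V)\ge\dots\ge\nu_r(V)>0$. By definition, $\nu_i(X)^{1/m}\to\mu_i$ as $m\to\infty$. The projection formula gives
$$\prod_{i=1}^r\nu_i(V)=\deg(\varphi|_V)\,\frac{L^r\cdot\varphi(V)}{L^r\cdot V}.\tag{1}$$

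**Proposition 3.2.** *Let $0<\alpha<\beta$ be rational numbers, neither equal to a multiplier of $f$, and put $e=\#\{i:\alpha<\mu_i<\beta\}$. For every sufficiently large $m$ there is a nonempty open set $W\subset X$ with the following properties.*

*(a) For each $y\in W$, the map $\varphi$ is defined and étale at $y$ and at $\varphi(y)$.*

*(b) For every subvariety $V$ of dimension $r$ meeting $W$, and $1\le i\le r-e$,*
$$\nu_{i+e}(V)\ge\alpha^m\ \Longrightarrow\ \nu_i(\varphi(V))>\beta^m .$$

*(c) If $e=0$, there is $c>0$ such that, for all $y\in W(\mathbf k)$,*
$$h(\varphi y)\le\tfrac14\big(\beta^{-m}h(\varphi^2y)+\alpha^mh(y)\big)+c .$$

*Proof.* Start with any $W$ satisfying (a). We may assume $e<d$. Let $Y\subset X^3$ be the closure of $\{(y,\varphi y,\varphi^2y):y\in W\}$, and let $A_0,A_1,A_2$ be the three pullbacks of $L$. For $V$ meeting $W$, let $T\subset Y$ be its strict transform. The $A_j$ are nef and big on $T$. Put
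$$w_T(a,b)=A_2^a\cdot A_1^{r-a-b}\cdot A_0^b\cdot T>0\qquad(a,b\ge0,\ a+b\le r).$$
By (F2),
$$w_T(a+1,b+1)\,w_T(a,b)\le2\,w_T(a+1,b)\,w_T(a,b+1)\qquad(a+b\le r-2).\tag{2}$$
Also $w_T(a,0)=\deg(\varphi|_V)\deg_a(\varphi(V))$ and $w_T(0,b)=\deg_{r-b}(V)$. Iterating (2) gives, for $a+b\le r-1$,
$$\frac{w_T(a+1,b)}{w_T(a,b)}\le2^d\,\nu_{a+1}(\varphi(V)),\qquad \frac{w_T(a,b+1)}{w_T(a,b)}\le\frac{2^d}{\nu_{r-b}(V)}.\tag{3}$$

*Mixed degrees on $Y$.* We claim that
$$\lim_{m\to\infty}w_Y(a,b)^{1/m}=\lambda_a\lambda_{d-b}.\tag{4}$$
This is a case of the mixed degree computation in [X4]; here is a proof. Fix $a$ and put $Q(b)=w_Y(a,b)/w_Y(0,b)$. By (2), $Q(b+1)\le2^aQ(b)$ for $b<d-a$. Hence
$$2^{-d^2}Q(d-a)\le Q(b)\le2^{d^2}Q(0).$$
The two extreme terms are
$$Q(0)=\frac{A_1^a\cdot A_0^{d-a}}{L^d},\qquad Q(d-a)=\frac{A_2^a\cdot A_0^{d-a}}{A_1^a\cdot A_0^{d-a}},$$
and their $m$-th roots both tend to $\lambda_a$. Since $w_Y(0,b)^{1/m}\to\lambda_{d-b}$, this proves (4).

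*Application of Lemma 3.1.* Put $B=\beta^{-m}A_2+\alpha^mA_0$ and $\tau=2^{-d-2}$. Let $a_0=\#\{i:\mu_i>\beta\}$ and $b_0=\#\{i:\mu_i<\alpha\}$, so that $a_0+b_0=d-e$. By (4), the $m$-th root of $\beta^{-ma}\alpha^{mb}w_Y(a,b)$ tends to
$$\lambda_d\prod_{i\le a}\frac{\mu_i}{\beta}\prod_{i>d-b}\frac{\alpha}{\mu_i}.$$
This expression has its unique maximum at $(a,b)=(a_0,b_0)$. That term occurs in the binomial expansion of $A_1^e\cdot B^{d-e}$, but not in that of $A_1^{e+1}\cdot B^{d-e-1}$. So Lemma 3.1 applies with $A=A_1$ for all large $m$. Remove from $W$ the first projection of the resulting set $Z$.

Given $V$ and $i$ as in (b), take $a=i-1$, $b=r-e-i$ and $\Omega=A_2^aA_0^b$. The lemma gives
$$w_T(a,b)\le\tau\big(\beta^{-m}w_T(a+1,b)+\alpha^mw_T(a,b+1)\big).$$
By (3),
$$4\le\beta^{-m}\nu_i(\varphi(V))+\frac{\alpha^m}{\nu_{i+e}(V)},$$
which implies (b).

If $e=0$, then $\tau B-A_1$ is big by (F1). After shrinking $W$, (c) follows from (F3). ∎

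Let $\rho_1>\dots>\rho_s$ be the distinct multipliers of $f$, with multiplicities $e_1,\dots,e_s$. Fix rational numbers $0<\alpha_l<\rho_l<\beta_l$, so close to $\rho_l$ that:

* **(B1)** The intervals $[\alpha_l,\beta_l]$ are disjoint. Moreover $\alpha_1>1$ if $\rho_1>1$, and $\beta_s<1$ if $\rho_s<1$.
* **(B2)** If integers $0\le n_l\le e_l$ satisfy $\prod\alpha_l^{n_l}\le\lambda_d\le\prod\beta_l^{n_l}$, then $\prod\rho_l^{n_l}=\lambda_d$.

Condition (B2) can be arranged because there are only finitely many tuples $(n_l)$.

**Proposition 3.3.** *For every sufficiently large $m$ there is a nonempty open set $W\subset X$ with the following property. Let $N\ge1$, and let $V_j$, for $j\in\mathbb Z/N$, be subvarieties of dimension $r\ge1$, all meeting $W$, with $\varphi(V_j)=V_{j+1}$. Then there is a nondecreasing map $\iota:\{1,\dots,r\}\to\{1,\dots,s\}$, taking each value $l$ at most $e_l$ times, such that*
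$$\alpha_{\iota(i)}^m\le\nu_i(V_j)\le\beta_{\iota(i)}^m\qquad\text{for all }i,j.$$
*If moreover $\deg(\varphi^N|_{V_0})=\deg\varphi^N$, then $\prod_{i=1}^r\rho_{\iota(i)}=\lambda_d$.*

*Proof.* Apply Proposition 3.2 to each interval $(\alpha_l,\beta_l)$ and each gap $(\beta_{l+1},\alpha_l)$, and intersect the resulting open sets.

For large $m$, (F1) shows that $\beta_1^mA_0-A_1$ and $\alpha_s^{-m}A_1-A_0$ are big on $\Gamma_X$. Choose effective $\mathbb Q$-divisors representing them, and remove the first projections of their supports from $W$. Intersecting these divisors with $A_1^{i-1}A_0^{r-i}\cdot\Gamma_V$ gives
$$\alpha_s^m\le\nu_i(V)\le\beta_1^m$$
for every $V$ meeting $W$.

Fix $i$ and $l<s$. If $\nu_i(V_j)\ge\beta_{l+1}^m$ for some $j$, then Proposition 3.2(b), with $e=0$, gives $\nu_i(V_{j+1})>\alpha_l^m>\beta_{l+1}^m$. Going around the cycle, we get $\nu_i(V_j)>\alpha_l^m$ for all $j$. So, for each gap, the numbers $\nu_i(V_j)^{1/m}$ lie either all above it or all below it. This defines $\iota(i)$. The map $\iota$ is nondecreasing because $\nu_i$ is nonincreasing in $i$.

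If $\iota$ took the value $l$ more than $e_l$ times, then $\iota(i)=\iota(i+e_l)=l$ for some $i$. Thus $\nu_{i+e_l}(V_0)\ge\alpha_l^m$ and $\nu_i(V_1)\le\beta_l^m$. This contradicts Proposition 3.2(b) for $(\alpha_l,\beta_l)$.

Finally, multiplying (1) around the cycle gives
$$\prod_{j}\prod_i\nu_i(V_j)=\deg(\varphi^N|_{V_0}).$$
If this equals $\lambda_d^{mN}$, then $\prod_i\alpha_{\iota(i)}\le\lambda_d\le\prod_i\beta_{\iota(i)}$, and (B2) applies. ∎

## 4. Orbit closures of full topological degree

In this section $\varphi=f^m$ is any iterate, and $W\subset X$ is any nonempty affine open set on which $\varphi$ is an étale morphism to $X$.

The next lemma is known; see [Am2], [BGT], [X3]. What matters for us is that the integer $N$ is fixed **before** the starting point is chosen.

**Lemma 4.1.** *There exist*

* *a finite extension $K/K_0$ over which $W$ is defined,*
* *a finite extension $E/\mathbb Q_p$ and an embedding $\mathbf k\hookrightarrow\overline E$ making $K$ a dense subfield of $E$,*
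* *an integer $N\ge1$ and a nonempty $p$-adically open set $D\subset W(E)$,*

*such that the following hold, with $g=\varphi^N$.*

*(a) $\varphi^j(D)\subset W$ for all $j\ge0$, and $g$ maps $D$ bijectively onto itself.*

*(b) For $x\in D$, $j\ge0$ and $a\in\mathcal O(W)$, the sequence $\big(a(\varphi^jg^qx)\big)_{q\in\mathbb Z}$ is identically zero or has finitely many zeros. Here negative powers of $g$ are taken in $D$.*

*Proof.* Spread out over a finitely generated ring $R$ whose fraction field $K_1$ is finite over $K_0$. We get a smooth projective model $\mathcal X$ with geometrically irreducible fibres, an affine open set $\mathcal W$ meeting every fibre, and an étale morphism $\varphi:\mathcal W\to\mathcal X$. By (F6), embed $R$ in $\mathbb Z_p$ with $p\ge3$, and extend the embedding to $\mathbf k\hookrightarrow\overline{\mathbb Q}_p$.

By (F7), there is $u\in\mathcal W(\overline{\mathbb F}_p)$ with $\varphi(u)=\mathrm{Frob}^n(u)$. Then $\varphi^j(u)=\mathrm{Frob}^{nj}(u)\in\mathcal W$ for all $j\ge0$. In particular $u$ is periodic, say of period $N_0$. Take an unramified extension $E=\mathbb Q_p(\zeta)$, with $\zeta$ a root of unity, over whose residue field $u$ is rational. Put $K=K_1(\zeta)$. Let $D\subset\mathcal W(\mathcal O_E)$ be the set of points reducing to $u$. Then $\varphi^j(D)\subset W$ for all $j\ge0$.

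The completed local ring at $u$ is $\mathcal O_E[[z_1,\dots,z_d]]$. The substitution $z=pw$ identifies $D$ with $\mathcal O_E^d$, and turns elements of this ring into restricted power series in $w$.

In the coordinates $z$, the map $\varphi^{N_0}$ has constant term divisible by $p$ and linear part invertible modulo $p$. In the coordinates $w$, it is therefore a restricted power series congruent modulo $p$ to an invertible affine map over a finite field. Some iterate $g=\varphi^N$ is thus congruent to the identity.

Take $G$ from (F8). By continuity, $G(G(w,t),t')=G(w,t+t')$ for all $t,t'\in\mathbb Z_p$. So $g$ is bijective on $D$, and $g^q=G(\cdot,q)$ for all $q\in\mathbb Z$. This proves (a).

The function $a\circ\varphi^j$ is a $\mathbf k$-linear combination of elements of the local ring at $u$. So the sequence in (b) is given by a restricted power series in $q$ over a finite extension of $E$. Strassmann's theorem proves (b). ∎

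Fix these data, and put
$$W'=\{y\in W:\ \varphi^j(y)\in W\text{ for }1\le j\le N\}.$$
Then $W'$ is open and defined over $K$, it contains $D$, and $g:W'\to X$ is étale.

For $x\in D\cap X(\mathbf k)$, define a two-sided orbit by
$$x_{qN+j}=\varphi^jg^q(x)\qquad(q\in\mathbb Z,\ 0\le j<N).$$
Then $\varphi(x_n)=x_{n+1}$ for all $n$. Since $g|_{W'}$ is quasi-finite, all the $x_n$ lie in $W(\mathbf k)$. For $j\in\mathbb Z/N$, let $V_j$ be the Zariski closure of $\{x_n:n\equiv j\bmod N\}$.

**Lemma 4.2.**

*(a) Each proper closed subset of $V_j$ contains $x_{qN+j}$ for only finitely many $q\in\mathbb Z$. The $V_j$ are irreducible, have the same dimension, and satisfy $\varphi(V_j)=V_{j+1}$.*

*(b) $V_0$ is defined over $K(x)$ and is smooth at $x$.*

*(c) If $[K(x_{-N}):K(x)]=\deg g$, then $\deg(g|_{V_0})=\deg g$.*

*Proof.* (a) By Lemma 4.1(b), a regular function on $W$ that vanishes at $x_{qN+j}$ for infinitely many $q$ vanishes on $V_j\cap W$. This gives the first assertion, and irreducibility follows by the pigeonhole principle. The rest holds because $\varphi(x_n)=x_{n+1}$ and $\varphi|_W$ is étale.

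(b) By (a), $V_0$ is the closure of $\{g^qx:q\ge0\}\subset X(K(x))$. So it is defined over $K(x)$, and $g^qx$ is a smooth point of $V_0$ for some $q\ge0$. Since $g^q$ is étale at $x$, its differential embeds $T_xV_0$ in $T_{g^qx}V_0$. Hence $\dim T_xV_0\le\dim V_0$.

(c) The point $x_{-N}$ lies in $V_0\cap W'$ and maps to $x$ under $g$. By (b), the same holds for its $\deg g$ conjugates over $K(x)$. Since $x$ is a normal point of $V_0$, (F5) gives $\deg(g|_{V_0})\ge\deg g$. The reverse inequality follows from (F5) applied to $g:W'\to X$. ∎

We now find points satisfying the hypothesis of (c), with control on three consecutive heights. Write $h_n=h(x_n)$.

**Lemma 4.3.** *Let $Z\subset X$ be a proper closed set. There is a sequence of points $x\in(D\cap X(\mathbf k))\setminus Z$, each satisfying $[K(x_{-N}):K(x)]=\deg g$, along which*
$$h_{-1},h_0,h_1\to\infty,\qquad \frac{h_1}{h_0}\to\nu_1(X),\qquad \frac{h_0}{h_{-1}}\to\nu_d(X).$$

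*Proof.* Choose a birational morphism $X'\to X$ over $K$, with $X'$ smooth and projective, which is an isomorphism over $W'$ and on which each $\varphi^j$, for $0\le j\le N+1$, becomes a morphism $\psi_j:X'\to X$. The morphism
$$\Pi=\pi\circ\psi_N:X'\to\mathbb P^d$$
is generically finite of degree $\Delta=\deg\pi\cdot\deg g$.

Choose a nonempty open set $O\subset\mathbb P^d_K$ over which $\Pi$ is finite étale, with $\Pi^{-1}(O)\subset W'$ and $\pi^{-1}(O)\cap Z=\emptyset$. The set $D$ is Zariski dense, and étale maps are $p$-adically open. So $\Pi(D)\cap O(E)$ is nonempty and open in $\mathbb P^d(E)$.

By Bertini's theorems (see [Laz, Theorem 3.3.1]), the preimage $C=\Pi^{-1}(\Lambda)$ of a general line $\Lambda$ is a smooth, geometrically irreducible curve. If $d=1$, take $\Lambda=\mathbb P^1$. As $K$ is dense in $E$, the $K$-points of $\Pi(D)\cap O(E)$ are Zariski dense. So we can choose such a line over $K$ through one of these points. Choose a coordinate $t$ on $\Lambda$, defined over $K$, vanishing at that point.

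By (F4), there are infinitely many $t\in\mathbb Q$ for which the corresponding point $b_t\in\Lambda(K)$ lies in $\Pi(D)\cap O(E)$ and $\Pi^{-1}(b_t)$ is a single closed point of degree $\Delta$. For each such $t$, choose $y\in D$ with $\Pi(y)=b_t$, and put $x=g(y)$. Then $y\in X(\mathbf k)$, $x\notin Z$, $y=x_{-N}$, and
$$[K(y):K(x)]\,[K(x):K]=\deg g\cdot\deg\pi .$$
By (F5), the two factors on the left are at most $\deg g$ and $\deg\pi$ respectively. Hence $[K(y):K(x)]=\deg g$.

The points $x$ are distinct and have bounded degree, so $h_0\to\infty$ by Northcott. We have $y\in C$ and $h_n=h(\psi_{N+n}(y))$ for $n=-1,0,1$. The class of $C$ is $(\psi_N^*L)^{d-1}$, so the projection formula gives
$$\frac{\psi_{N+1}^*L\cdot C}{\psi_N^*L\cdot C}=\frac{\deg_1(X)}{\deg_0(X)}=\nu_1(X),\qquad \frac{\psi_N^*L\cdot C}{\psi_{N-1}^*L\cdot C}=\frac{\deg_d(X)}{\deg_{d-1}(X)}=\nu_d(X).$$
The remaining limits follow from (F3) on $C$. ∎

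**Remark.** This section already proves Zhang's conjecture. If $f$ is polarized of degree $q$, take $m=1$ and $x$ as in Lemma 4.3. Lemma 4.2(c) then reads $q^{N\dim V_0}=q^{Nd}$, so $V_0=X$.

The last lemma is a form of Cantat's theorem [Ca].

**Lemma 4.4.** *Suppose that infinitely many prime divisors $V$ meeting $W'$ satisfy $g(V)=V$ and $\deg(g|_V)=\deg g$. Then $f$ has a nonconstant invariant rational function.*

*Proof.* A general point of such a $V$ has $\deg g$ preimages in $V\cap W'$. By (F5), it has no others in $W'$. Since $g|_{W'}$ is étale, the divisor $(g|_{W'})^*V$ is reduced and each of its components dominates $V$. Therefore $(g|_{W'})^*V=V|_{W'}$. Summing over Galois conjugates gives infinitely many prime divisors of $X_K$ with this property.

Let $\mathcal G\subset K(X)^*$ be the group of functions whose divisors are supported on these prime divisors. The group $\operatorname{Pic}(X_K)$ is finitely generated, by the theorem of the base and the Mordell–Weil–Néron theorem [La, Chapter 6]. So $\mathcal G/K^*$ has infinite rank.

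For $u\in\mathcal G$, the function $g^*u/u$ is a unit on $W'_K$, and $\mathcal O(W'_K)^*/K^*$ is finitely generated. Hence there are $u_0,\dots,u_d\in\mathcal G$, multiplicatively independent modulo $K^*$, with $g^*u_i\in K^*u_i$.

These $d+1$ functions are algebraically dependent over $K$. Monomials in them are eigenvectors of $g^*$, and eigenvectors with distinct eigenvalues are linearly independent. So two distinct monomials have the same eigenvalue. Their ratio $v$ is nonconstant and $g$-invariant.

The elementary symmetric functions of $v,f^*v,\dots,(f^{mN-1})^*v$ are $f$-invariant. They are not all constant, since $v$ is not algebraic over $\mathbf k$. ∎

## 5. Proof of Theorem A

**Step 1: choices.** Take $m$ large enough for Proposition 3.3, for Proposition 3.2(c) in every gap $(\beta_{l+1},\alpha_l)$, and so that
$$\nu_1(X)>\alpha_1^m,\qquad\nu_d(X)<\beta_s^m,\qquad\alpha_l^m>(d+1)\beta_{l+1}^m\quad(1\le l<s).\tag{5}$$
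Choose an affine open set $W$ as in those propositions, small enough that $f^i(W)\subset U$ for $0\le i<m$. Let $c>0$ be a constant valid in Proposition 3.2(c) for every gap. Apply Section 4 to $\varphi=f^m$ and $W$.

Let $Z\subset X$ be any proper closed set containing the fixed points of $g|_{W'}$. Such sets exist because $f$ has infinite order. By Lemma 4.3, Lemma 4.2(c) and (5), there is $x\in(D\cap X(\mathbf k))\setminus Z$ with
$$\deg(g|_{V_0})=\deg g,\qquad h_{-1},h_1\ge2c,\qquad h_1\ge\alpha_1^mh_0,\qquad h_0\le\beta_s^mh_{-1}.\tag{6}$$

The $f$-orbit of $x$ is well defined and lies in $U$. Its closure has dimension $r=\dim V_0$. We have $r\ge1$, because $V_0$ is irreducible and $g(x)\ne x$. Proposition 3.3, applied to the cycle $(V_j)$, gives a map $\iota$ with
$$\prod_{i=1}^r\rho_{\iota(i)}=\lambda_d.\tag{7}$$

**Step 2: height inequalities.** All the $x_n$ lie in $W$. So Proposition 3.2(c) gives, for $1\le l<s$ and $n\in\mathbb Z$,
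$$h_n\ge2c\ \Longrightarrow\ 2h_n\le\alpha_l^{-m}h_{n+1}+\beta_{l+1}^mh_{n-1}.\tag{8}$$

By (F1), the divisors $(d+1)\nu_1(V_0)A_0-A_1$ and $(d+1)\nu_r(V_0)^{-1}A_1-A_0$ are big on $\Gamma_{V_0}$. By Lemma 4.2(a), a proper closed subset of $\Gamma_{V_0}$ contains $(x_{qN},x_{qN+1})$ for only finitely many $q$. Thus (F3) gives, as $q\to\pm\infty$,
$$h_{qN+1}\le(d+1)\,\nu_1(V_0)\,h_{qN}+O(1),\tag{9}$$
$$h_{qN}\le(d+1)\,\nu_r(V_0)^{-1}h_{qN+1}+O(1).\tag{10}$$

**Step 3: $\iota(1)=1$.** This is trivial if $s=1$. Suppose $s\ge2$. Since $\prod\mu_i\ge1$, we have $\rho_1>1$, and so $\alpha_1>1$.

Suppose $h_n\ge2c$ and $h_n\ge\alpha_1^mh_{n-1}$. Then $\beta_2^mh_{n-1}\le h_n$, and (8) with $l=1$ gives $h_{n+1}\ge\alpha_1^mh_n\ge2c$. By (6) and induction, $h_{n+1}\ge\alpha_1^mh_n$ for all $n\ge0$. In particular, $h_n\to\infty$ as $n\to+\infty$.

Let $q\to+\infty$ in (9), and use (5):
$$\nu_1(V_0)\ge\frac{\alpha_1^m}{d+1}>\beta_2^m.$$
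Hence $\iota(1)=1$.

**Step 4: if $\mu_d<1$, then $\iota(r)=s$.** In this case $s\ge2$ and $\beta_s<1$.

Suppose $h_n\ge2c$ and $h_{n+1}\le\beta_s^mh_n$. Then $\alpha_{s-1}^{-m}h_{n+1}\le h_n$, and (8) with $l=s-1$ gives $h_n\le\beta_s^mh_{n-1}$. In particular $h_{n-1}\ge2c$. By (6) and descending induction, $h_{n+1}\le\beta_s^mh_n$ for all $n\le-1$. Thus $h_n\to\infty$ as $n\to-\infty$.

Let $q\to-\infty$ in (10), and use (5):
$$\nu_r(V_0)\le(d+1)\beta_s^m<\alpha_{s-1}^m.$$
Hence $\iota(r)=s$.

**Step 5: the resonance.** The map $\iota$ takes each value $l$ at most $e_l$ times. So there is a set $J\subset\{1,\dots,d\}$ of cardinality $r$ such that $(\mu_j)_{j\in J}$ and $(\rho_{\iota(i)})_{1\le i\le r}$ agree as multisets. By Steps 3 and 4, we can choose $J$ to contain $1$, and also to contain $d$ if $\mu_d<1$. These two requirements are compatible, since $\mu_1\ne\mu_d$ in the latter case.

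Let $I$ be the complement of $J$. By (7), $\prod_{i\in I}\mu_i=1$. So either $I$ is empty and the orbit is dense, or $I$ is a resonance and the orbit closure has codimension $d-r=|I|$.

**Step 6: hypersurfaces.** The data $K,g,W'$ were fixed before $Z$ was chosen. Suppose that every point produced in Step 1 has $r=d-1$. By successively enlarging $Z$ to contain the varieties $V_0$ already found, we obtain infinitely many divisors as in Lemma 4.4. Then $f$ has a nonconstant invariant rational function. If $f$ has no such function, some choice of $x$ therefore has $r\ne d-1$.

Finally, a map of finite order has a nonconstant invariant rational function. So the hypothesis of ZDO implies that $f$ has infinite order, and the last assertion of the theorem follows. ∎

## 6. Proofs of the corollaries

**Corollary B.** If $\mu_d>1$, every multiplier exceeds $1$. So $f$ has infinite order and no resonance, and Theorem A gives a dense orbit.

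A polarized endomorphism is int-amplified. If $L$ and $f^*L-L$ are ample, then $f^*L-(1+\varepsilon)L$ is nef for some $\varepsilon>0$. Hence $f^{n*}L-(1+\varepsilon)^nL$ is nef for all $n$, and
$$(f^{n*}L)^d\ge(1+\varepsilon)^n\,(f^{n*}L)^{d-1}\cdot L.$$
Thus $\mu_d\ge1+\varepsilon$. ∎

**Corollary C.** Suppose $I$ is a resonance with $|I|\ge2$. Then $d\ge3$, which proves (1).

If $d\in I$, then $\mu_d\ge1$, so $\mu_i=1$ for all $i\in I$. By monotonicity, $\mu_{d-1}=\mu_d=1$.

For $d=3$, we must have $I=\{2,3\}$, so $\lambda_1=\lambda_2=\lambda_3$. For $d=4$, either $4\in I$ and $\lambda_2=\lambda_3=\lambda_4$, or $I=\{2,3\}$ and $\lambda_1=\lambda_3$. This proves (2) and (3).

If $\lambda_3<\lambda_1$, then $\mu_2\mu_3<1$ and $\mu_i<1$ for $i\ge3$. Hence $\prod_{i\in I}\mu_i\le\mu_2\mu_3<1$. If $\lambda_{d-2}<\lambda_d$, then $\mu_{d-1}\mu_d>1$ and $\mu_i>1$ for $i\le d-1$. Hence $\prod_{i\in I}\mu_i\ge\mu_{d-1}\mu_d>1$. Both contradict the definition of a resonance, which proves (4). ∎

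**Corollary D.** The forward orbit of an algebraic point is defined over a single number field. So a dense orbit gives potential density, and (1) follows from Corollary B.

For (2), the variety of lines on a general cubic fourfold has dimension four and carries Voisin's rational self-map. Over a nonempty open subset $S$ of the space of cubics over $\mathbb Q$, these maps form a family of dominant rational self-maps of smooth projective varieties. By [Am1, Theorem 8], the generic member has $(\lambda_1,\dots,\lambda_4)=(7,31,28,16)$. Its multipliers are
$$7,\quad \tfrac{31}{7},\quad \tfrac{28}{31},\quad \tfrac47,$$
and no nonempty subproduct equals $1$.

In such a family, each $\lambda_i$ is lower semicontinuous for the Zariski topology on the scheme $S$ [X4, §1.3]. So it never exceeds its generic value, and for every $\varepsilon>0$ it is within $\varepsilon$ of that value on a nonempty open set. For small $\varepsilon$, the maps over the intersection of these open sets have infinite order and no resonance. Theorem A gives each of them a dense orbit. ∎

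## References

[ABR] E. Amerik, F. Bogomolov, M. Rovinsky, *Remarks on endomorphisms and rational points*, Compos. Math. 147 (2011).

[AC] E. Amerik, F. Campana, *Fibrations méromorphes sur certaines variétés à fibré canonique trivial*, Pure Appl. Math. Q. 4 (2008).

[Am1] E. Amerik, *A computation of invariants of a rational self-map*, arXiv:0707.3947.

[Am2] E. Amerik, *Existence of non-preperiodic algebraic points for a rational self-map of infinite order*, Math. Res. Lett. 18 (2011).

[AV] E. Amerik, C. Voisin, *Potential density of rational points on the variety of lines of a cubic fourfold*, Duke Math. J. 145 (2008).

[BGT] J. Bell, D. Ghioca, T. Tucker, *The dynamical Mordell–Lang problem for étale maps*, Amer. J. Math. 132 (2010).

[Ca] S. Cantat, *Invariant hypersurfaces of holomorphic dynamical systems*, Math. Res. Lett. 17 (2010).

[Cs] J. W. S. Cassels, *An embedding theorem for fields*, Bull. Austral. Math. Soc. 14 (1976).

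[DS] T.-C. Dinh, N. Sibony, *Une borne supérieure pour l'entropie topologique d'une application rationnelle*, Ann. of Math. 161 (2005).

[Fa] N. Fakhruddin, *The algebraic dynamics of generic endomorphisms of $\mathbb P^n$*, Algebra Number Theory 8 (2014).

[GSa] D. Ghioca, M. Satriano, *Density of orbits of dominant regular self-maps of semiabelian varieties*, arXiv:1708.06221.

[GSc] D. Ghioca, T. Scanlon, *Density of orbits of endomorphisms of abelian varieties*, arXiv:1412.2029.

[JSZ] J. Jia, T. Shibata, D.-Q. Zhang, *Potential density of projective varieties having an int-amplified endomorphism*, New York J. Math. 28 (2022).

[JXZ] J. Jia, J. Xie, D.-Q. Zhang, *Surjective endomorphisms of projective surfaces: the existence of infinitely many dense orbits*, Math. Z. 303 (2023).

[La] S. Lang, *Fundamentals of Diophantine Geometry*, Springer, 1983.

[Laz] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

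[Ma] Y. Matsuzawa, *Existence of arithmetic degrees for generic orbits and dynamical Lang–Siegel problem*, J. Reine Angew. Math. (2025).

[Mo] A. Moriwaki, *Arithmetic height functions over finitely generated fields*, Invent. Math. 140 (2000).

[MS] A. Medvedev, T. Scanlon, *Invariant varieties for polynomial dynamical systems*, Ann. of Math. 179 (2014).

[MW] Y. Matsuzawa, L. Wang, *Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps*, Trans. Amer. Math. Soc. 377 (2024).

[MX] Y. Matsuzawa, J. Xie, *Arithmetic degree and its application to Zariski dense orbit conjecture*, arXiv:2409.06160.

[Po] B. Poonen, *$p$-adic interpolation of iterates*, Bull. Lond. Math. Soc. 46 (2014).

[SXY] J. Song, J. Xie, S. Yang, *Arithmetic degrees are cohomological Lyapunov multipliers*, arXiv preprint, July 2025.

[Tr] T. T. Truong, *Relative dynamical degrees of correspondences over a field of arbitrary characteristic*, J. Reine Angew. Math. 758 (2020).

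[Va] Y. Varshavsky, *Intersection of a correspondence with a graph of Frobenius*, J. Algebraic Geom. 27 (2018).

[X1] J. Xie, *Periodic points of birational transformations on projective surfaces*, Duke Math. J. 164 (2015).

[X2] J. Xie, *The existence of Zariski dense orbits for polynomial endomorphisms of the affine plane*, arXiv:1510.07684.

[X3] J. Xie, *The existence of Zariski dense orbits for endomorphisms of projective surfaces* (with an appendix in collaboration with T. Tucker), arXiv:1905.07021.

[X4] J. Xie, *Algebraic dynamics and recursive inequalities*, arXiv:2402.12678.

[X5] J. Xie, *Numerical action for endomorphisms*, arXiv:2502.04779.

[Zh] S.-W. Zhang, *Distributions in algebraic dynamics*, Surveys in Differential Geometry X, International Press, 2006.
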